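\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{co}[tm]{Corollary}
\newtheorem{re}[tm]{Remark}
\newtheorem{pr}[tm]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\hk}{\mathsf{p}}

\begin{document}

\title{A pathwise approximation of diffusions\\
by random walks on a Riemannian manifold\\
at the Koml\'os--Major--Tusn\'ady rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the rate of convergence on path space in the diffusion approximation theorem. Consider a random walk on a closed Riemannian manifold with time step $h$ and jumps of size $O(\sqrt h)$. Suppose that the first two conditional moments of its jumps agree with those of an elliptic diffusion up to $O(h^{3/2})$. We couple the two processes so that their uniform distance is of order $\sqrt h\log(1/h)$, and we show that this order cannot be improved for any such walk. Neither the Markov property nor any regularity of the jump law is required. As an application, we obtain an error estimate for the graph discretization of Feynman--Kac functional integrals on complete manifolds. The same method extends the $O(\log N)$ strong approximation of Koml\'os, Major and Tusn\'ady from independent sums to vector-valued martingales, and to Birkhoff sums of expanding maps.
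\end{abstract}

\section{Introduction}

Let $M$ be a complete connected Riemannian manifold of dimension $n$, let $b$ be a smooth vector field, and let $V\ge0$ be a smooth function on $M$. We write $(Y_t)$ for the diffusion generated by $\LL=\Delta+b$. Every smooth elliptic diffusion operator has this form for a suitable metric. Our subject is the approximation of the functional integral
\begin{equation}\label{FK}
\E\Big[\exp\Big(-\int_0^TV(Y_t)\dd t\Big)F\big((Y_t)_{0\le t\le T}\big)\Big]
\end{equation}
by finite sums over the paths of a random walk.

When $F$ depends only on $Y_T$, the integral \eqref{FK} is the semigroup generated by $\LL-V$. Ishiwata and Kawabi \cite{IK22} approximated this semigroup by a non-symmetric random walk on a partition $\X$ of $M$, with jumps of range $\rho$. For closed $M$ and smooth test functions, their error is of order $\rho+|\X|/\rho^2$, where $|\X|$ is the mesh. An estimate of this kind concerns one time. It gives no rate for the maximum of a function along the path, for example. For general $F$, convergence is known for many schemes. See \cite{Jor75} for geodesic random walks, \cite{SV79,KD01} for Markov chains, and \cite{AD99} for finite dimensional integrals. A rate which is uniform over Lipschitz functionals amounts to a coupling in which the walk stays close to the diffusion at all times.

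For sums of $N$ independent identically distributed variables with an exponential moment, the best coupling is known. Koml\'os, Major and Tusn\'ady \cite{KMT75} obtained the error $O(\log N)$ on the line. After work of Einmahl \cite{Ein89}, Zaitsev \cite{Zai98} obtained it in $\R^n$. Another proof for the simple random walk is due to Chatterjee \cite{Cha12}. With time step $h=1/N$ this error is $\sqrt h\log(1/h)$. These proofs cut the sum into halves and rely on the independence of the summands. The jump law of a walk on a partition depends irregularly on the current cell, and the structure which remains is that of a martingale. For martingales the classical tool is the Skorokhod embedding \cite{Str67}, which does not go below $N^{1/4}$ even for independent summands \cite{Kie69}.

In the present paper we show that the rate of \cite{KMT75} holds without independence. On a closed manifold, a bound on the jumps and the consistency of two conditional moments give the rate $\sqrt h\log(1/h)$ (Theorem \ref{main}). No walk with such jumps does better (Theorem \ref{lower}). For the walk of \cite{IK22} this yields the pathwise error
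\[
\rho\log(1/\rho)+|\X|/\rho^2
\]
on compact subsets of any complete manifold, and the same error for \eqref{FK} (Theorem \ref{graph} and Corollary \ref{integral}). In $\R^n$ we also allow unbounded jumps and fluctuating conditional covariances (Theorem \ref{mart}).

The idea is easiest to describe in units in which the time step and the jumps have size one. Let $Y^j$ be a diffusion started at time $j$ near the position of the walk. Given the walk up to time $j-1$, the processes $Y^{j-1}$ and $Y^j$ are diffusions whose initial laws nearly share their first two moments. If they are driven forward by the same noise, their initial discrepancy persists. We drive their \emph{time reversals} by the same noise. The reversed drifts differ by about $(t-j)^{-2}$ at time $t$, so the paths differ by about $(t-j)^{-1}$. Summation over $j$ gives a logarithm.

Some ingredients are borrowed. Replacing one step at a time after a Gaussian smoothing is Lindeberg's method, in the form used by Bolthausen \cite{Bol82} for the law of a martingale at one time. For time reversal see \cite{HP86}. Comparing two reversed diffusions through their drifts is familiar from the analysis of score-based sampling, and related stochastic constructions give central limit theorems at one time in \cite{EMZ20}. The new point is that the backward coupling controls all later times at once, with errors that can be summed.

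Let us describe other related works. For dependent sequences, errors below $N^{1/4}$ have been obtained when independence can be recovered, as for functions of independent variables \cite{BLW14} and for Markov chains with regeneration \cite{MR15}. For expanding maps, \cite{Gou10} gives $N^{1/4+\varepsilon}$, \cite{Kor18} gives $N^{\varepsilon}$, and \cite{CDKM20} gives $(\log N)^a$ with $a\ge2$ for real observables. Kurtz \cite{Kur78} applied \cite{KMT75} to density dependent chains, which are time changes of independent Poisson processes. Pathwise couplings for Euler schemes with Gaussian increments are studied in \cite{AJK14,Dav14}, and \cite{FK24} obtains a small power of $h$ for difference equations with mixing noise. For graph discretizations, see \cite{BIK14} on spectra, \cite{CW26} on semigroups and \cite{IKT26} on hydrodynamic limits. To our knowledge, Theorem \ref{main} is new already for the geodesic random walk on the sphere, and Theorem \ref{mart} for real martingales with bounded increments and constant conditional variance.

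Section 2 contains the framework and the statements. The upper bounds are proved in Section 3 and the lower bound in Section 4. Section 5 gives examples.

\section{Framework and main results}

\subsection{Notations}

We denote by $d$ the geodesic distance, by $\mathfrak m$ the volume measure, and by $B_r(x)$ an open ball. Manifolds are connected and have no boundary. For a vector $\xi$ we put $\xi^{\otimes2}=\xi\xi^{\top}$. Matrices carry the operator norm, and $I$ is the identity. Brownian motion in $\R^n$ has generator $\Delta/2$. The $L^p$-norm of a random variable is $\|\cdot\|_p$.

We enlarge the probability space by independent uniform variables whenever necessary, and use them to sample from conditional laws. We call them \emph{auxiliary variables}. The letters $c,C$ denote positive constants, which depend only on the data named in the theorem being proved.

\subsection{Locally consistent walks}

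Let $M$ be closed. Let $\Lambda\ge1$ and $\eta\ge0$, and let $h>0$ be such that $\Lambda\sqrt h$ is less than the injectivity radius. We consider an $M$-valued process $(Z_k)_{k\ge0}$, adapted to a filtration $(\F_k)$ and started at a point $x$. We impose the following almost sure conditions for all $k$.
\begin{description}
\item[(L1):] $d(Z_k,Z_{k+1})\le\Lambda\sqrt h$.
\item[(L2):] The jump $\xi_{k+1}=\exp_{Z_k}^{-1}Z_{k+1}$ satisfies
\[
\big|\E[\xi_{k+1}\mid\F_k]-hb(Z_k)\big|\le h\eta,\qquad
\big|\E[\xi_{k+1}^{\otimes2}\mid\F_k]-2hI\big|\le h\eta .
\]
\end{description}
This is a quantitative form of the local consistency of \cite{SV79,KD01}. Under {\bf(L1)}, condition {\bf(L2)} holds with $C\eta$ in place of $\eta$ as soon as
\begin{equation}\label{generator}
\big|\E[f(Z_{k+1})\mid\F_k]-f(Z_k)-h\LL f(Z_k)\big|\le h\eta\|f\|_{C^3},\qquad f\in C^3(M).
\end{equation}
Indeed, it suffices to test \eqref{generator} with cut-offs of the normal coordinates at $Z_k$ and of their pairwise products.

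\subsection{Random walk in a flow with killing}

We recall the walk of \cite{IK22} on a complete manifold. Let $\X$ be a locally finite partition of $M$ into measurable cells, with mesh $|\X|=\sup_{X\in\X}\operatorname{diam}X$. Choose a reference point $x(X)$ in each cell $X$. Let $\varphi$ be the flow of $b$. For $\rho>|\X|$, put
\[
h=\frac{\rho^2}{2(n+2)} .
\]
Let $\mathcal N(X)$ be the union of the cells at Hausdorff distance less than $\rho$ from the cell containing $\varphi_h(x(X))$. The transition probability is
\[
P_V(X,X')=\big(1-hV(x(X))\big)_+\frac{\mathfrak m(X')}{\mathfrak m(\mathcal N(X))}
\quad\text{if }X'\subset\mathcal N(X),
\]
and is zero for the other cells. The missing mass goes to a cemetery. All the mass goes there if the flow line from $x(X)$ does not exist up to time $h$.

\subsection{Main results}

\begin{tm}\label{main}
Let $M$ be closed, $T>0$ and $1\le p<\infty$. There are $h_0,C>0$, depending only on $M,b,T,\Lambda,p$, with the following property. If $h\le h_0$ and $(Z_k)$ satisfies {\bf(L1)} and {\bf(L2)}, then one can construct an $\LL$-diffusion $Y$ with $Y_0=x$ such that
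\[
\Big\|\sup_{0\le t\le T}d\big(Z_{\lfloor t/h\rfloor},Y_t\big)\Big\|_p
\le C\Big(\sqrt h\log\frac1h+\eta\Big).
\]
\end{tm}

The first term cannot be improved for any walk.

\begin{tm}\label{lower}
Let $M$ be closed and $T>0$. There are $h_0,c>0$, depending only on $M,b,T,\Lambda$, such that for $h\le h_0$ every coupling of an $\LL$-diffusion with a process satisfying {\bf(L1)} obeys
\[
\PP\Big(\sup_{0\le t\le T}d\big(Z_{\lfloor t/h\rfloor},Y_t\big)<\frac{\sqrt h}{16\Lambda}\log\frac1h\Big)
\le\exp\Big(-\frac{c}{\sqrt h\log(1/h)}\Big).
\]
\end{tm}

Thus, if $\eta=O(\sqrt h\log(1/h))$, the $p$-Wasserstein distance between the two laws on path space, for the uniform metric, has exact order $\sqrt h\log(1/h)$. For the graph discretization we have the following result.

\begin{tm}\label{graph}
Let $M$ be complete, $K\subset M$ compact, $T>0$ and $1\le p<\infty$. There are $\rho_0,C>0$, depending only on $M,K,b,T,p$, with the following property. Let $\rho\le\rho_0$ and $|\X|\le\rho^2$. Let $Z_k$ be the reference point of the cell visited at step $k$ by the walk with transition probability $P_0$, where $Z_0=x\in K$. Then one can construct an $\LL$-diffusion $Y$ with $Y_0=x$ such that
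\[
\Big\|\sup_{0\le t\le T\wedge\zeta_K}d\big(Z_{\lfloor t/h\rfloor},Y_t\big)\Big\|_p
\le C\Big(\rho\log\frac1\rho+\frac{|\X|}{\rho^2}\Big).
\]
Here $\zeta_K$ is the first time at which one of the two processes leaves $K$.
\end{tm}

If $M$ is closed, we may take $K=M$, so that $\zeta_K=\infty$.

\begin{co}\label{integral}
In the setting of Theorem {\rm\ref{graph}}, let $F$ be a measurable functional of c\`adl\`ag paths on $[0,T]$. Suppose that $|F|\le1$, that $F$ is $1$-Lipschitz for the uniform metric, and that $F$ vanishes on paths which leave $K$ or explode. Let $X_0$ be the cell of $x$ and let $N=\lfloor T/h\rfloor$. Then the finite sum
\[
\sum_{X_1,\dots,X_N\in\X}F\Big(\big(x(X_{\lfloor t/h\rfloor})\big)_{0\le t\le T}\Big)\prod_{k=1}^NP_V(X_{k-1},X_k)
\]
differs from \eqref{FK} by at most $C(\rho\log(1/\rho)+|\X|/\rho^2)$. The constants may now depend on $V$, but they do not depend on $F$.
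\end{co}

In Euclidean space we can weaken both {\bf(L1)} and {\bf(L2)}.

\begin{tm}\label{mart}
Let $(S_k,\F_k)_{k\ge0}$ be an $\R^n$-valued martingale with $S_0=0$. Suppose that for some $\Lambda\ge1$ and all $k\le l$, almost surely,
\begin{equation}\label{martcond}
\E\big[e^{|S_{k+1}-S_k|/\Lambda}\mid\F_k\big]\le2,\qquad
\big|\E[(S_l-S_k)^{\otimes2}\mid\F_k]-(l-k)I\big|\le\Lambda .
\end{equation}
{\rm(1)} There is $C=C(n,\Lambda)$ such that, for every $N\ge3$ and $L\ge\log N$, one can construct a standard Brownian motion $W$ with
\[
\PP\Big(\max_{k\le N}|S_k-W_k|>CL\Big)\le e^{-L}.
\]
The construction uses only $\F_N$ and auxiliary variables, and $W$ is independent of $\F_0$.

\noindent{\rm(2)} One can construct a standard Brownian motion $W$ such that $S_k-W_k=O(\log k)$ almost surely.
\end{tm}

\begin{re}
For independent identically distributed increments, part {\rm(2)} is the almost sure theorem of {\rm\cite{KMT75,Zai98}}. Those papers obtain the inequality in {\rm(1)} with one coupling for all $L$, whereas our coupling depends on $L$. Similarly, the coupling in Theorem {\rm\ref{main}} depends on $p$. Our couplings use the future of the walk.
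\end{re}

\section{Proof of main results}

\subsection{Summation of the errors}

For a continuous path $y$ on $[0,2N]$ in a metric space and an integer $1\le k\le2N$, we put
\[
Q_k(y)=\sum_{j=1}^k\int_k^{2N}\frac{d(y_s,y_j)^2}{(1+s-j)^3}\dd s .
\]
We will use the elementary inequality
\begin{equation}\label{count}
\sum_{j=1}^k\int_k^{2N}f(s-j)\dd s\le\int_0^{2N}(1+v)f(v)\dd v,\qquad f\ge0 .
\end{equation}
The first lemma is deterministic. Its conditions (a) and (b) alone would give an error of order $L^2$. Condition (c) reduces this to $L$.

\begin{lm}\label{sum}
Let $N\ge2$, $\kappa\ge1$, $L\ge1$ and $\log N\le\kappa L$. Let $z_j$ be points and $y^j:[j,2N]\to\mathcal X$ be continuous paths in a metric space $\mathcal X$, for $0\le j\le N$. Put $u_j(s)=s-j+L$. Assume the following.
\begin{itemize}
\item[\rm(a)] $d(z_{j-1},z_j)\le\kappa L$ and $d(y^j_s,z_j)^2\le\kappa Lu_j(s)$ for all admissible $j$ and $s$.
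\item[\rm(b)] There are $e_1,\dots,e_N\ge0$ such that, for $1\le j\le N$ and $j\le t\le2N$,
\[
d(y^{j-1}_t,y^j_t)\le e_j+\kappa\int_t^{2N}\Big(1+\frac{d(y^j_s,z_{j-1})^2}{u_j(s)}\Big)\frac{\dd s}{u_j(s)^2}.
\]
\item[\rm(c)] $Q_k(y^0)\le\kappa L$ for $1\le k\le2N$.
\end{itemize}
Then
\[
\max_{0\le j\le N}\ \sup_{j\le t\le j+1}d(y^0_t,z_j)\le C(\kappa)\Big(L+\sum_{j=1}^Ne_j\Big).
\]
\end{lm}

\begin{proof}
Put $D=L+\max_j\sup_{j\le t\le2N}d(y^0_t,y^j_t)$. This is finite by continuity. By (a), it suffices to bound $D$.

Condition (a), and the triangle inequality through $y^0_s$, $y^0_j$ and $y^j_j$, give the two bounds
\begin{equation}\label{two}
d(y^j_s,z_{j-1})^2\le CLu_j(s),\qquad
d(y^j_s,z_{j-1})^2\le2d(y^0_s,y^0_j)^2+CD^2 .
\end{equation}
Fix $t\ge1$, put $k=\lfloor t\rfloor$, and sum (b) over $j\le k\wedge N$. We use the first bound in \eqref{two} where $u_j(s)\le D^2/L$, and the second elsewhere. By \eqref{count}, the sum is at most
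\[
\sum_je_j+C\int_L^{2N+L}\frac{\dd u}u+CL\int_L^{D^2/L}\frac{\dd u}u
+CD^2\int_{D^2/L}^\infty\frac{\dd u}{u^2}+CQ_k(y^0).
\]
Consequently
\[
D\le\sum_je_j+CL+CL\log(D/L).
\]
The last term is at most $D/2+C'L$, and the lemma follows.
\end{proof}

The next lemma will verify (c). Its proof uses the usual Gaussian linearization of a quadratic form, as in \cite{HKZ12}.

\begin{lm}\label{square}
Let $m$ be a continuous real martingale with $\dd\langle m\rangle_t\le\dd t$. There is an absolute constant $C$ such that, for $N\ge2$, $1\le k\le2N$ and $\lambda\ge0$,
\[
\PP\big(Q_k(m)>C(\log N+\lambda)\big)\le e^{-\lambda}.
\]
\end{lm}

\begin{proof}
Let $\omega$ be the measure $(1+s-j)^{-3}\dd s$ on $\{1,\dots,k\}\times[k,2N]$. Define $J:L^2(0,2N)\to L^2(\omega)$ by $Jf(j,s)=\int_j^sf$. We extend $f$ by zero. By \eqref{count} and Hardy's inequality,
\[
\|Jf\|^2\le\int_0^\infty\Big(\int_{k-v}^{k+v}|f|\Big)^2\frac{\dd v}{(1+v)^2}\le8\|f\|^2 .
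\]
The squared Hilbert--Schmidt norm of $J$ is $\int(s-j)\dd\omega\le\log(1+2N)$.

Let $s_i$ be the singular values of $J$, and let $\phi_i\in L^2(0,2N)$ be corresponding orthonormal singular vectors. Expanding $\mathbf 1_{[j,s]}$ in the $\phi_i$ gives
\[
Q_k(m)=\sum_is_i^2\Big(\int\phi_i\dd m\Big)^2 .
\]
Let $g_i$ be independent standard normal variables, independent of $m$, and put $\theta=1/32$. For deterministic $f$ we have $\E\exp(\int f\dd m)\le\exp(\|f\|^2/2)$. Hence, for any finite set of indices,
\begin{align*}
\E\exp\Big(\theta\sum_is_i^2\Big(\int\phi_i\dd m\Big)^2\Big)
&=\E\exp\Big(\sqrt{2\theta}\int\sum_ig_is_i\phi_i\dd m\Big)\\
&\le\E\exp\Big(\theta\sum_is_i^2g_i^2\Big)\le\exp\Big(2\theta\sum_is_i^2\Big).
\end{align*}
The last step uses $\theta s_i^2\le1/4$. Monotone convergence and Markov's inequality complete the proof.
\end{proof}

\subsection{Backward coupling in Euclidean space}

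Let $\gamma_\Sigma$ be the centred Gaussian density with covariance $\Sigma$. Let $\xi$ be a random vector, $H$ a random symmetric matrix, and $G$ a fixed symmetric matrix, such that
\begin{equation}\label{match}
\E\xi=0,\qquad\E e^{|\xi|/\Lambda}\le2,\qquad|H|,|G|\le\Lambda+1,\qquad\E[\xi^{\otimes2}+H]=G .
\end{equation}
We do not assume that $\xi$ and $H$ are independent. For $u\ge2\Lambda+2$ we put
\[
\Sigma_u=uI+G,\qquad\mu_u=\gamma_{\Sigma_u},\qquad
\nu_u(y)=\E\gamma_{uI+H}(y-\xi),\qquad r_u=\nu_u/\mu_u .
\]
Both $\mu_u$ and $\nu_u$ solve the equation $\partial_uf=\Delta f/2$.

\begin{lm}\label{flat}
There are $c_0,C>0$, depending only on $n$ and $\Lambda$, with the following properties.

\noindent{\rm(1)} If $u\ge1/c_0$ and $|y|\le c_0u$, then
\[
|\nabla\log r_u(y)|\le\frac C{u^2}\Big(1+\frac{|y|^2}u\Big).
\]
{\rm(2)} Let $u_0\ge1/c_0$, and let $(Y'_u)_{u\ge u_0}$ be a Brownian motion with initial density $\nu_{u_0}$. Then
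\begin{equation}\label{map}
Y_u=Y'_u-\int_u^\infty\Sigma_u\Sigma_v^{-1}\nabla\log r_v(Y'_v)\dd v,\qquad u\ge u_0,
\end{equation}
is a Brownian motion with initial density $\mu_{u_0}$.
\end{lm}

\begin{proof}
(1) Put $a=y/u$, $\delta=|a|^2+1/u$ and $w=\gamma_{uI+H}(y-\xi)/\gamma_{uI}(y)$. Then
\[
\log w=\xi\cdot a-\frac{|\xi|^2}{2u}+O\Big(\delta+\frac{|\xi|^2}{u^2}\Big).
\]
For small $c_0$, this is at most $|\xi|/(2\Lambda)+C$. Since $|e^t-1-t|\le t^2e^{t_+}$, we obtain
\[
|w-1-\xi\cdot a|\le C\delta(1+|\xi|)^4e^{|\xi|/(2\Lambda)} .
\]
It follows from \eqref{match} that
\[
\E w=1+O(\delta)\ge\tfrac12,\qquad\E[w(\xi+Ha)]=Ga+O(\delta),
\]
where we have decreased $c_0$ if necessary. Moreover,
\[
(uI+H)^{-1}(y-\xi)=a-\frac{\xi+Ha}u+O\Big(\frac{1+|\xi|}{u^2}\Big).
\]
Therefore
\[
\nabla\log\nu_u(y)=-\frac{\E[w\,(uI+H)^{-1}(y-\xi)]}{\E w}=-a+\frac{Ga}u+O\Big(\frac\delta u\Big).
\]
The vector $\nabla\log\mu_u(y)=-\Sigma_u^{-1}y$ has the same expansion. This proves (1).

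(2) We have $|\Sigma_u\Sigma_v^{-1}|\le1$ for $u\le v$. The integral in \eqref{map} converges almost surely, by (1) and the law of the iterated logarithm.

Fix $u_1>u_0$. By the time reversal formula \cite{HP86}, there is a standard Brownian motion $B$, independent of $Y'_{u_1}$, such that
\[
Y'_u=Y'_{u_1}+\int_u^{u_1}\nabla\log\nu_v(Y'_v)\dd v+B_{u_1-u},\qquad u_0\le u\le u_1 .
\]
Define $\bar Y$ by \eqref{map} with the upper limit $u_1$ in place of $\infty$. The difference $D=Y'-\bar Y$ vanishes at $u_1$ and satisfies $\dot D_u=\Sigma_u^{-1}D_u-\nabla\log r_u(Y'_u)$. Hence
\[
\bar Y_u=Y'_{u_1}-\int_u^{u_1}\Sigma_v^{-1}\bar Y_v\dd v+B_{u_1-u}.
\]
This linear equation is the time reversed equation of a Brownian motion with densities $\mu_u$. Thus $\bar Y$ and that Brownian motion have the same conditional law given the value at $u_1$. The total variation distance of their laws is therefore at most $\|\mu_{u_1}-\nu_{u_1}\|_{L^1}$.

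This norm tends to zero as $u_1\to\infty$. Indeed, after dilation by $u_1^{-1/2}$, both densities tend to $\gamma_I$ in $L^1$. At the same time $\bar Y\to Y$ locally uniformly, almost surely. This proves (2).
\end{proof}

\begin{proof}[{\bfseries Proof of Theorem \ref{mart}}]
(1) For $j\le N$, put
\[
\xi_j=S_j-S_{j-1},\qquad G_j=\E[(S_N-S_j)^{\otimes2}\mid\F_j]-(N-j)I .
\]
Then $|G_j|\le\Lambda$. The martingale property gives
\begin{equation}\label{Gj}
\E[\xi_j^{\otimes2}+G_j-I\mid\F_{j-1}]=G_{j-1}.
\end{equation}
Let $\tau=AL$, where $A\ge\max\{1/c_0,2\Lambda+2\}$ will be fixed below. We construct processes $(Y^j_t)_{t\ge j}$, in the order $j=N,N-1,\dots,0$, with the following property.
\begin{quote}
Given $\F_j$, the process $Y^j$ is a Brownian motion whose initial value is Gaussian with mean $S_j$ and covariance $\tau I+G_j$.
\end{quote}
We sample $Y^N$ from this conditional law. Suppose that $Y^j$ has been constructed. We condition on $\F_{j-1}$ and put
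\[
\xi=\xi_j,\qquad H=G_j-I,\qquad G=G_{j-1},\qquad u=t-j+1+\tau .
\]
By \eqref{martcond} and \eqref{Gj}, condition \eqref{match} holds. The conditional law of $Y'_u=Y^j_t-S_{j-1}$ given $\F_{j-1}$ is the average of its conditional laws given $\F_j$. Hence $Y'$ is a Brownian motion with densities $\nu_u$ for $u\ge\tau+1$.

We define $Y$ by \eqref{map} and set $Y^{j-1}_t=S_{j-1}+Y_u$ for $t\ge j$. This formula is measurable in $Y'$ and in the conditional law of $(\xi,H)$. By Lemma \ref{flat}(2), $Y^{j-1}$ has the required conditional law on $[j,\infty)$. We complete it on $[j-1,j]$ by sampling from the corresponding Gaussian conditional law with a new auxiliary variable. This finishes the induction. The process $W_t=Y^0_t-Y^0_0$ is a standard Brownian motion independent of $\F_0$.

There is $C_0=C_0(n,\Lambda)$, independent of $A$, such that the following bounds hold simultaneously with probability at least $1-e^{-L}$:
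\begin{gather*}
|\xi_j|\le C_0L\quad(1\le j\le N),\qquad Q_k(Y^0)\le C_0L\quad(1\le k\le2N),\\
|Y^j_s-S_j|^2\le C_0v(L+\log v)\quad(0\le j\le N,\ s\ge j,\ v=s-j+\tau).
\end{gather*}
The first follows from \eqref{martcond}, and the second from Lemma \ref{square}. The third follows from the Gaussian maximal inequality on each dyadic range of $v$. In each case the union over $j$ or $k$ costs a factor of at most $2N\le2e^L$.

We work on this event. Choose $A=A(n,\Lambda)$ so large that the bounds imply
\[
|Y^j_s-S_{j-1}|\le c_0(s-j+1+\tau)\qquad(1\le j\le N,\ s\ge j).
\]
Then Lemma \ref{flat}(1) applies throughout the integral in \eqref{map}. The part of this integral with $s\ge2N$ is at most
\[
C\int_N^\infty\frac{L+\log v}{v^2}\dd v\le\frac{CL}N .
\]
Since $s-j+\tau$ is comparable to $s-j+L$, Lemma \ref{sum} applies with $z_j=S_j$, $y^j=Y^j$ and $e_j=CL/N$. It gives $\max_{j\le N}|Y^0_j-S_j|\le CL$. In particular $|Y^0_0|\le CL$, and (1) follows.

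(2) Put $N_0=0$ and $N_i=2^{2^i}$ for $i\ge1$. Apply (1) to the increments of $S$ on $[N_{i-1},N_i]$, with $L=\log N_i$ and new auxiliary variables for each $i$. The resulting Brownian motion is independent of the $\sigma$-field generated by $\F_{N_{i-1}}$ and the earlier auxiliary variables. Hence it is independent of the earlier Brownian motions, and their concatenation $W$ is a Brownian motion.

By the Borel--Cantelli lemma, the error made on the $i$-th block is $O(2^i)$ almost surely. For $N_{i-1}<k\le N_i$, the accumulated error is therefore $O(2^i)=O(\log k)$.
\end{proof}

\subsection{Backward coupling on a closed manifold}

In this subsection $M$ is closed, $p\ge2$, and $h$ is small. Let $\hk_t(x,y)$ be the transition density of the $\LL$-diffusion with respect to $\mathfrak m$. We need its classical behaviour near the diagonal; see for instance \cite{Ben88}.

\begin{lm}\label{kernel}
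There are $r_0,t_0\in(0,1)$, with $r_0$ less than the injectivity radius, such that
\[
\hk_t(x,y)=(4\pi t)^{-n/2}e^{-d(x,y)^2/4t}\,a(t,x,y)\qquad(0<t\le t_0,\ d(x,y)\le r_0),
\]
where $\log a$ and its derivatives in $(t,x,y)$ up to order five are bounded.
\end{lm}

\begin{proof}
We recall how this follows from the usual parametrix \cite[Theorem 2.30]{BGV92}. Write $d=d(x,y)$ and fix a small $r_1>0$. On $\{d\le r_1\}$ there are smooth functions $a_i$, with $a_0>0$, such that
\[
E_q=(4\pi t)^{-n/2}e^{-d^2/4t}\sum_{i\le q}t^ia_i
\]
satisfies $(\partial_t-\LL_x)E_q=-(4\pi t)^{-n/2}e^{-d^2/4t}t^q\LL_xa_q$. Moreover, $\hk_t-E_q\to0$ in $C^5$ as $t\to0$ if $q$ is large.

Let $w$ be a $y$-derivative of $\hk_t-E_q$ of order at most five, and put $\beta=t^le^{-d^2/4t}$. For large $l$,
\[
(\partial_t-\LL_x)\beta=\big(l+\tfrac14\LL_xd^2\big)\beta/t\ge\beta/t .
\]
Given $l$, we have $|(\partial_t-\LL_x)w|\le C\beta/t$ for large $q$. On $\{d=r_1\}$, the Gaussian upper bound and interior estimates give $|w|\le Ce^{-c/t}$. The maximum principle yields $|w|\le C(\beta+e^{-c/t})$, and hence $|w|\le C\beta$ where $d^2\le c$.

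The function $\beta$ varies by a bounded factor on cylinders of radius $t$ and duration $t^2$. Interior estimates on these cylinders give the same bound for the $(t,x)$-derivatives of $w$, with the loss of a fixed power of $t$. Taking $l$ large proves the lemma.
\end{proof}

We embed $M$ isometrically in a Euclidean space. The ambient distance is comparable to $d$, and $\Delta$ is the sum of the squares of the projected coordinate fields. Thus the $\LL$-diffusion $(y_t)$ solves a stochastic differential equation with smooth coefficients \cite{Hsu02}. Each of its ambient coordinates is a martingale with bounded rate of quadratic variation, plus a bounded drift. With $T_1=2T+3$, it follows that
\begin{equation}\label{tail}
\PP\Big(\sup_{s\le t}d(y_0,y_s)^2>\lambda t\Big)\le Ce^{-c\lambda}\qquad(0<t\le T_1,\ \lambda>0).
\end{equation}
We put
\[
L=\log(1/h),\qquad\tau=hL .
\]
Applying \eqref{tail} on dyadic time intervals, we can fix $A\ge16p$ such that, for every starting point,
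\begin{equation}\label{confine}
\PP\big(d(y_0,y_u)^2>AuL/4\text{ for some }u\in[\tau,T_1]\big)\le h^{2p}.
\end{equation}
Finally, we put $R=r_0/4$ and $t_*=R^2/(AL)$. For small $h$ we have $\tau+h<t_*<\min\{t_0,T\}$.

The next proposition replaces Lemma \ref{flat}. We couple backward only from time $t_*$, before which the paths stay in one chart with high probability. The error left at time $t_*$ is carried forward. It is small enough to be summed over $T/h$ steps.

\begin{pr}\label{step}
Let $x\in M$, and let $\xi$ be a random vector in $T_xM$ with $|\xi|\le\Lambda\sqrt h$, mean $hb(x)$ and covariance $2hI$. Put
\[
\mu_u=\hk_u(x,\cdot),\qquad\nu_u=\E\,\hk_{u-h}(\exp_x\xi,\cdot).
\]
There is a coupling of $\LL$-diffusions $(Y_u)_{u\ge\tau}$ and $(Y'_u)_{u\ge\tau+h}$, with densities $\mu_u$ and $\nu_u$, such that
\begin{equation}\label{stepbound}
d(Y_u,Y'_u)\le e+Ch^{3/2}\int_{u\wedge t_*}^{t_*}\Big(1+\frac{d(x,Y'_v)^2}v\Big)\frac{\dd v}{v^2}
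\qquad(\tau+h\le u\le T_1).
\end{equation}
Here $e\ge0$ is a random variable with $\|e\|_p\le Ch^{3/2}L$. The constant $C$ does not depend on $x$ or on the law of $\xi$.
\end{pr}

\begin{proof}
We use normal coordinates at $x$ and put $r_u=\nu_u/\mu_u$. Since $|\xi|\le\Lambda\sqrt h$, it follows from \eqref{confine} that, in any coupling,
\begin{equation}\label{both}
\PP\big(\max\{d(x,Y_u),d(x,Y'_u)\}^2\ge AuL\text{ for some }u\in[\tau+h,t_*]\big)\le2h^{2p}.
\end{equation}

\emph{Step 1: the ratio of the densities.} We show that
\begin{equation}\label{score}
|\nabla\log r_u(y)|\le\frac{Ch^{3/2}}{u^2}\Big(1+\frac{|y|^2}u\Big)
\qquad(\tau\le u\le t_*,\ |y|^2\le4AuL).
\end{equation}
Put $\theta=u^{-1/2}+|y|/u$. In this region $|y|\le r_0/2$, $1\le1/u\le\theta^2$ and $\sqrt h\,\theta\le C$. For $0\le s\le h$ and $|z|\le\Lambda\sqrt h$, we put
\[
f(s,z,y)=\frac{\hk_{u-s}(z,y)}{\hk_u(0,y)},\qquad\ell=\log f .
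\]
Then $r_u(y)=\E f(h,\xi,y)$.

The function $d(z,y)^2$ is smooth and is $O(|z-y|^2)$, and its first derivatives are $O(|z-y|)$. Also $|z-y|\le Cu\theta$. Hence Lemma \ref{kernel} gives
\begin{equation}\label{ell}
|\partial_s^i\partial_z^\alpha\ell|\le C\theta^{q},\qquad
|\partial_y\partial_s^i\partial_z^\alpha\ell|\le C\theta^{q-1}/u,\qquad q=2i+|\alpha|,
\end{equation}
for $1\le q\le4$. Since $\ell(0,0,\cdot)=0$ and $\sqrt h\,\theta\le C$, integration in $(s,z)$ shows that \eqref{ell} also holds for $q=0$. It follows that $c\le f\le C$, and that $\phi=\partial_yf$ satisfies
\[
|\partial_s^i\partial_z^\alpha\phi|\le C\theta^{q-1}/u\qquad(0\le q\le4).
\]
We have $\phi(0,0,y)=0$ and $\E\xi^{\otimes2}=2hI+O(h^2)$. Taylor's formula therefore yields
\[
\E\phi(h,\xi,y)=h\Big(\partial_s+b(x)\cdot\partial_z+\sum_i\partial_{z_i}^2\Big)\phi(0,0,y)
+O\Big(\frac{h^{3/2}\theta^2+h^2\theta^3}u\Big).
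\]
At the centre of normal coordinates, $\LL=\sum_i\partial_{z_i}^2+b(x)\cdot\partial_z$. Thus the first term on the right vanishes, by the $y$-derivative of Kolmogorov's backward equation. We obtain $|\partial_yr_u|\le Ch^{3/2}\theta^2/u$. Since $r_u\ge c$, this proves \eqref{score}.

\emph{Step 2: coupling at time $t_*$.} Take a smooth cut-off function $\chi$ on $\R^n$ which equals one on $\{|y|\le R\}$ and is supported in $\{|y|<2R\}$. With $g$ the metric tensor, put
\[
\Phi(y)=\frac{|y|^2}{4t_*}-\chi(y)\log\Big(a(t_*,0,y)\sqrt{\det g(y)}\Big),\qquad
\psi(y)=\chi(y)\log\frac{r_{t_*}(y)}{r_{t_*}(0)} .
\]
For small $h$, Lemma \ref{kernel} and \eqref{score} give
\[
\operatorname{Hess}\Phi\ge\frac I{4t_*},\qquad|\psi|\le1,\qquad
|\nabla\psi(y)|\le\frac{Ch^{3/2}}{t_*^2}\Big(1+\frac{|y|^2}{t_*}\Big),
\]
where the derivatives are Euclidean. Let $\hat\mu$ and $\hat\nu$ be the probability densities on $\R^n$ proportional to $e^{-\Phi}$ and $e^{-\Phi+\psi}$. Both are comparable to $\gamma_{2t_*I}$.

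Consider the stationary Langevin diffusions $\Xi$ and $\Xi'$ with drifts $-\nabla\Phi$ and $-\nabla\Phi+\nabla\psi$, driven by the same noise $\sqrt2\dd B$. The convexity of $\Phi$ gives
\[
|\Xi_s-\Xi'_s|\le e^{-s/4t_*}|\Xi_0-\Xi'_0|+\int_0^se^{-(s-v)/4t_*}|\nabla\psi(\Xi'_v)|\dd v .
\]
We have $\|\nabla\psi(\Xi'_v)\|_p\le Ch^{3/2}/t_*^2$. For large $s$ we thus obtain a coupling of $\hat\mu$ and $\hat\nu$ whose distance has $L^p$-norm at most $Ch^{3/2}/t_*$.

Conditioned on $\{|y|\le R\}$, the laws $\hat\mu$ and $\hat\nu$ coincide with $\mu_{t_*}\mathfrak m$ and $\nu_{t_*}\mathfrak m$. All four laws give mass at most $Ch^{2p}$ to the complement of this ball. This follows from \eqref{both} and from $e^{-R^2/8t_*}=h^{A/8}$. Since $M$ has finite diameter, we can couple $Y_{t_*}$ and $Y'_{t_*}$ so that
\begin{equation}\label{terminal}
\|d(Y_{t_*},Y'_{t_*})\|_p\le Ch^{3/2}L .
\end{equation}

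\emph{Step 3: the future.} After time $t_*$ we solve the stochastic differential equation of $\LL$ from both points, with the same new Brownian motion. The standard $L^p$-estimate for the dependence on the initial value and \eqref{terminal} give
\begin{equation}\label{future}
\Big\|\sup_{t_*\le u\le T_1}d(Y_u,Y'_u)\Big\|_p\le Ch^{3/2}L .
\end{equation}

\emph{Step 4: the past.} In the reversed time $s=t_*-u$, the two diffusions have the generators
\[
\Delta-b+2\nabla\log\mu_u\qquad\text{and}\qquad\Delta-b+2\nabla\log\nu_u ;
\]
see \cite{HP86}. The coefficients are smooth on $M$ for $u\ge\tau$. We solve the two reversed equations from $Y_{t_*}$ and $Y'_{t_*}$, down to $u=\tau$ and $u=\tau+h$ respectively. We use the same vector fields and the same Brownian motion $B$, independent of all that precedes. By the Markov property, $Y$ and $Y'$ have the required laws.

We stop when one of the processes reaches $|y|^2=AuL$. By Gauss's lemma, the Riemannian gradient of $d(x,\cdot)^2$ is $2y$. Hence, by Lemma \ref{kernel}, the equations up to this stopping time have the It\^o form
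\begin{align*}
\dd Y&=\sigma(Y)\dd B+\big(-Y/u+\beta(u,Y)\big)\dd s,\\
\dd Y'&=\sigma(Y')\dd B+\big(-Y'/u+\beta(u,Y')+2\nabla\log r_u(Y')\big)\dd s .
\end{align*}
Here $\sigma$ and $\beta$ are Lipschitz in $y$, uniformly in $x$ and $u$.

Put $D=(|Y'-Y|^2+h^3)^{1/2}$. The singular drift $-y/u$ makes a non-positive contribution to $\dd D$. It\^o's formula therefore gives
\[
\dd D=D\dd m+\alpha\dd s,\qquad\alpha\le C_1D+C|\nabla\log r_u(Y')|,
\]
where $m$ is a stopped martingale with $m_0=0$ and $\dd\langle m\rangle\le C\dd s$. With $\mathcal E_s=\exp(m_s-\langle m\rangle_s/2+C_1s)$, we obtain
\[
\dd(D/\mathcal E)\le C\mathcal E^{-1}|\nabla\log r_u(Y')|\dd s .
\]
Since $\langle m\rangle\le Ct_*\le C/L$, there is a constant $C_2$ with $\PP(\sup|m|>C_2)\le h^{2p}$. Let $\mathcal B$ be the union of this event and the event in \eqref{both}. Outside $\mathcal B$, no stopping occurs and $c\le\mathcal E\le C$. Thus
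\[
d(Y_u,Y'_u)\le C\Big(h^{3/2}+d(Y_{t_*},Y'_{t_*})+\int_u^{t_*}|\nabla\log r_v(Y'_v)|\dd v\Big)
\]
for $\tau+h\le u\le t_*$. By \eqref{score}, the bound \eqref{stepbound} holds with
\[
e=Ch^{3/2}+C\sup_{t_*\le u\le T_1}d(Y_u,Y'_u)+\operatorname{diam}(M)\mathbf 1_{\mathcal B}.
\]
Finally, \eqref{future} and $\PP(\mathcal B)\le3h^{2p}$ give $\|e\|_p\le Ch^{3/2}L$.
\end{proof}

\subsection{Convergence of paths}

\begin{proof}[{\bfseries Proof of Theorem \ref{main}}]
We may assume $p\ge2$. Since $M$ has finite diameter, we may also assume $\sqrt h\le\eta\le1/4$. Put $N=\lceil T/h\rceil$.

\emph{Step 1: reduction to a finite filtration.} Replace each $Z_k$ by a nearest point of a finite $h^2$-net containing $x$. After parallel transport, each jump changes by $O(h^2)$. Thus {\bf(L1)} and {\bf(L2)} hold with $2\Lambda$ and $2\eta$. By the tower property they also hold for the natural filtration of the new process. Hence we may assume that every $\F_k$ is finite.

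\emph{Step 2: reduction to exact moments.} Let $U_k$ be an orthonormal frame at $Z_k$, obtained from a fixed $U_0$ by parallel transport along the geodesic jumps. Put $v_{k+1}=U_k^{-1}\xi_{k+1}\in\R^n$. Then $U_{k+1}=\Psi(U_k,v_{k+1})$ for a smooth map $\Psi:O(M)\times\R^n\to O(M)$, where $O(M)$ is the orthonormal frame bundle.

Let $m_k$ and $\Gamma_k$ be the conditional mean and covariance of $v_{k+1}$ given $\F_k$. Let $\bar b(U)\in\R^n$ be the coordinates of $b$ in the frame $U$. We define $\tilde U_0=U_0$ and
\[
\tilde v_{k+1}=h\bar b(\tilde U_k)+\sqrt{2h}\,\Gamma_k^{-1/2}(v_{k+1}-m_k),\qquad
\tilde U_{k+1}=\Psi(\tilde U_k,\tilde v_{k+1}).
\]
The base points of the $\tilde U_k$ form an adapted process. Its jumps are bounded by $C\sqrt h$, and have conditional mean exactly $hb$ and conditional covariance exactly $2hI$.

Embed $O(M)$ in a Euclidean space and put $D_k=\tilde U_k-U_k$. By {\bf(L2)}, we have $|\tilde v_{k+1}-v_{k+1}|\le C(h|D_k|+\sqrt h\,\eta)$. We expand
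\[
\Psi(U,v)=U+\Psi_1(U)v+\Psi_2(U)v^{\otimes2}+O(|v|^3),
\]
with $\Psi_1$ and $\Psi_2$ smooth. Using {\bf(L2)} again and $\eta\ge\sqrt h$, we obtain
\[
|D_{k+1}-D_k|\le C\sqrt h(|D_k|+\eta),\qquad
\big|\E[D_{k+1}-D_k\mid\F_k]\big|\le Ch(|D_k|+\eta).
\]
The Burkholder--Davis--Gundy inequality then gives
\[
\E\max_{i\le k}|D_i|^p\le C\eta^p+Ch\sum_{i<k}\E|D_i|^p\qquad(k\le N).
\]
By Gronwall's lemma, $\|\max_{k\le N}|D_k|\|_p\le C\eta$. It therefore suffices to prove the bound $C\sqrt hL$ for a walk with exact moments, with a larger $\Lambda$. We denote this walk again by $Z$.

\emph{Step 3: construction of the diffusion.} We construct processes $(Y^j_s)_{s\ge j}$, in the order $j=N,N-1,\dots,0$, with the following property.
\begin{quote}
Given $\F_j$, the process $Y^j$ has the law of $(y_{\tau+(s-j)h})_{s\ge j}$, where $y$ is an $\LL$-diffusion started at $Z_j$.
\end{quote}
We sample $Y^N$ from this conditional law. Suppose that $Y^j$ has been constructed, and fix an atom of $\F_{j-1}$. Apply Proposition \ref{step} to $Z_{j-1}$ and to the conditional law of $\xi_j$. In the time variable $u=\tau+(s-j+1)h$, the conditional law of $Y^j$ on this atom is the law of $Y'$.

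Using a new auxiliary variable, we sample $(Y^{j-1},e_j)$ from the conditional law of $(Y,e)$ given $Y'=Y^j$. Then $Y^{j-1}$ has the required property. The bound \eqref{stepbound} holds for this pair, and $\|e_j\|_p\le Ch^{3/2}L$.

At the end we put $Y_{\tau+sh}=Y^0_s$ for $s\ge0$, and complete $Y$ on $[0,\tau]$ by a diffusion bridge from $x$. Then $Y$ is an $\LL$-diffusion started at $x$.

\emph{Step 4: summation.} We apply Lemma \ref{sum} in the metric $d/\sqrt h$, with $z_j=Z_j$ and $y^j=Y^j$. By \eqref{confine}, condition (a) fails with probability at most $(N+1)h^{2p}$. Condition (b), with $e_j/\sqrt h$ in place of $e_j$, follows from \eqref{stepbound}, because $u=h(u_j(s)+1)$ and $t_*\le Nh$.

For (c), write each ambient coordinate of $Y^0/\sqrt h$ as a martingale plus a drift. In the time $s$, the martingale has a bounded rate of quadratic variation, so Lemma \ref{square} applies to it. The drift is $O(\sqrt h)$. By \eqref{count}, it contributes at most $ChN\le C$ to $Q_k$. Hence (c) holds for a suitable constant $\kappa$, outside an event of probability $h^p$.

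Outside an event of probability $Ch^p$, we conclude that
\[
\sup_{t\le T}d\big(Z_{\lfloor t/h\rfloor},Y_{t+\tau}\big)\le C\Big(\sqrt hL+\sum_{j=1}^Ne_j\Big).
\]
By \eqref{tail} and a union bound, we also have $\sup_{t\le T}d(Y_t,Y_{t+\tau})\le C\sqrt{\tau L}=C\sqrt hL$ outside an event of probability $h^p$. The exceptional events contribute at most $Ch$ to the $L^p$-norm. Finally,
\[
\Big\|\sum_{j=1}^Ne_j\Big\|_p\le CNh^{3/2}L\le C\sqrt hL .
\]
This completes the proof.
\end{proof}

\begin{proof}[{\bfseries Proof of Theorem \ref{graph}}]
Let $K_1$ be the closed $1$-neighbourhood of $K$. It is compact because $M$ is complete. We first compute the moments of a jump from a reference point $z=x(X)\in K$. With $z'=\varphi_h(z)$, the definition of $\mathcal N(X)$ gives
\[
B_{\rho-2|\X|}(z')\subset\mathcal N(X)\subset B_{\rho+2|\X|}(z').
\]
Let $v$ be uniform in the ball of radius $\rho$ in $T_{z'}M$. The normalized volume on $\mathcal N(X)$ is within $C(|\X|/\rho+\rho^2)$ of the law of $\exp_{z'}v$ in total variation. The next position of the walk is obtained by sampling a point from this normalized volume and moving it to the reference point of its cell. The last operation moves the point by at most $|\X|$.

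If $\Pi$ denotes parallel transport from $z'$ to $z$, then
\[
\exp_z^{-1}\exp_{z'}v=hb(z)+\Pi v+O(\rho^3),\qquad
\E v=0,\qquad\E v^{\otimes2}=\frac{\rho^2}{n+2}I=2hI .
\]
All these jumps have size $O(\rho)$. Thus both moments in {\bf(L2)} have errors $O(\rho^3+|\X|)$. In other words, {\bf(L1)} and {\bf(L2)} hold for jumps from $K$, with $\eta=C(\rho+|\X|/\rho^2)$. This is the moment form of the generator estimate in \cite[Theorem 3.2]{IK22}.

By doubling a smooth compact domain, we find a closed Riemannian manifold $\hat M$ and a vector field $\hat b$ which agree with $M$ and $b$ near $K_1$. Let $\hat Z$ follow $Z$ up to and including its first jump out of $K$. Afterwards let it jump from $z$ to $\exp_z(h\hat b(z)+v)$, with $v$ uniform in the ball of radius $\rho$ in $T_z\hat M$.

Theorem \ref{main} applies to $\hat Z$ and gives a diffusion $\hat Y$ on $\hat M$. Let $Y$ follow $\hat Y$ until it leaves $K_1$, and continue as an $\LL$-diffusion on $M$ with new randomness. Up to time $\zeta_K$, the pairs $(Z,Y)$ and $(\hat Z,\hat Y)$ agree and stay in $K_1$. On $K_1$, the distance of $M$ is bounded by a constant multiple of that of $\hat M$. The theorem follows.
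\end{proof}

\begin{proof}[{\bfseries Proof of Corollary \ref{integral}}]
The sum in the statement equals
\[
\E\Big[F\big((Z_{\lfloor t/h\rfloor})_{t\le T}\big)\prod_{k<N}\big(1-hV(Z_k)\big)_+\Big].
\]
Apply Theorem \ref{graph} to $K_1$ with $p=1$, and let $D$ be the supremum appearing there. We compare the integrand above with that of \eqref{FK}.

If $D\ge1$, they differ by at most $2D$. If $D<1$ and $\zeta_{K_1}\le T$, both paths leave $K$, so both integrands vanish. If $\zeta_{K_1}>T$, they differ by at most $C(D+h)$, because $V$ is bounded and Lipschitz on $K_1$. Taking expectations proves the corollary.
\end{proof}

\section{Optimality of the rate}

The obstruction is the one known for independent sums from the Erd\H os--R\'enyi law \cite{ER70}. On some time interval of length comparable to $h\log(1/h)$, the diffusion moves farther than the walk can.

\begin{proof}[{\bfseries Proof of Theorem \ref{lower}}]
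Put $L=\log(1/h)$, $k=\lceil L/(4\Lambda)^2\rceil$ and $s=kh$. For small $h$ and any $y\in M$, the set
\[
\{y':\sqrt{sL}\le d(y,y')\le\sqrt{sL}+\sqrt s\}
\]
has volume at least $cs^{n/2}$. On this set $\hk_s(y,y')\ge cs^{-n/2}e^{-L/2}$, by Lemma \ref{kernel}. Thus the diffusion moves a distance at least $\sqrt{sL}$ in time $s$ with probability at least $c\sqrt h$.

By the Markov property, outside an event of probability
\[
(1-c\sqrt h)^{\lfloor T/s\rfloor}\le\exp\big(-c'/(\sqrt hL)\big),
\]
there is $i<\lfloor T/s\rfloor$ such that
\[
d(Y_{is},Y_{(i+1)s})\ge\sqrt{sL}\ge\frac{\sqrt hL}{4\Lambda}.
\]
On the other hand, {\bf(L1)} gives $d(Z_{ik},Z_{(i+1)k})\le k\Lambda\sqrt h\le\sqrt hL/(8\Lambda)$. At one of the two endpoints, the processes are therefore at distance at least $\sqrt hL/(16\Lambda)$.
\end{proof}

\section{Examples}

\subsection{Geodesic random walks and finite differences}

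On a closed manifold, consider the walk
\[
Z_{k+1}=\exp_{Z_k}\big(hb(Z_k)+\sqrt{2nh}\,v_{k+1}\big).
\]
Here $v_{k+1}$ may be uniform on the unit sphere of the tangent space, which gives the geodesic random walk. It may also be uniform on the $2n$ vectors $\pm\mathbf e_i$ of an orthonormal frame, chosen as an arbitrary measurable function of the past. In both cases {\bf(L1)} holds, and {\bf(L2)} holds with $\eta=O(h)$. By Theorems \ref{main} and \ref{lower}, the exact rate is $\sqrt h\log(1/h)$.

The same conclusion holds for every Markov chain on a torus which has jumps of size $O(\sqrt h)$ and satisfies \eqref{generator} with $\eta=O(\sqrt h)$ for a smooth elliptic operator. This includes the finite difference chains of \cite{KD01} for such operators. On a closed manifold, the walk of Section 2.3 with $V=0$ and $|\X|=O(\rho^3)$ has exact rate $\rho\log(1/\rho)$, whatever the shapes of the cells.

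\subsection{Crystal lattices and expanding maps}

Let $(Z_k)$ be a stationary Markov chain with transition operator $P$ and marginal law $\pi$. Let $\mathcal H$ be an algebra of bounded functions with $P\mathcal H\subset\mathcal H$. Suppose that for each $f\in\mathcal H$, the Poisson equation $g-Pg=f-\pi(f)$ has a solution $g\in\mathcal H$.

Take $f\in\mathcal H^n$ with $\pi(f)=0$, and let $g\in\mathcal H^n$ be a corresponding solution. The usual martingale
\[
S_k=\sum_{i=1}^k\big(g(Z_i)-Pg(Z_{i-1})\big)
\]
has bounded increments, and $S_k-\sum_{i=1}^kf(Z_i)$ is bounded. The conditional covariance of its next increment is $v(Z_k)$, where $v=P(g^{\otimes2})-(Pg)^{\otimes2}$. Put $\Sigma=\pi(v)$ and solve $G-PG=v-\Sigma$ entrywise. Then
\[
\E[(S_l-S_k)^{\otimes2}\mid\F_k]-(l-k)\Sigma=G(Z_k)-P^{l-k}G(Z_k),
\]
which is bounded. The martingale takes values in the range of $\Sigma$. After a linear change of coordinates in this range, it satisfies \eqref{martcond}, and Theorem \ref{mart} applies.

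One instance is the chain of traversed edges in the finite quotient of a crystal lattice, with $f$ the centred displacement of an edge. This gives the error $O(\log k)$ for the non-symmetric random walks studied in \cite{IKK17}; for finite chains such bounds are also accessible by regeneration. In the next instance the chain does not regenerate.

\begin{co}
Let $\Theta$ be a smooth expanding map of a closed manifold, and let $\pi$ be its absolutely continuous invariant probability measure. Let $f$ be an $\R^n$-valued H\"older function with $\pi(f)=0$, and let $x$ have law $\pi$. Then there are a non-negative definite matrix $\Sigma$ and, on an enlarged probability space, a standard Brownian motion $W$ such that
\[
\sum_{i=0}^{k-1}f(\Theta^ix)=\Sigma^{1/2}W_k+O(\log k)\quad\text{almost surely.}
\]
\end{co}

\begin{proof}
Let $P$ be the transfer operator of $\Theta$ with respect to $\pi$. It has a spectral gap on the algebra $\mathcal H$ of H\"older functions \cite{Bal00}, so the Poisson equation is solvable in $\mathcal H$.

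Let $N_i$ be as in the proof of Theorem \ref{mart}(2). The sequence
\[
\Theta^{N_i}x,\ \Theta^{N_i-1}x,\ \dots,\ \Theta^{N_{i-1}}x
\]
is a stationary Markov chain with transition operator $P$. We apply Theorem \ref{mart}(1) to its martingale, with $L=\log N_i$ and new auxiliary variables for each $i$.

The resulting Brownian motion is a function of $\Theta^{N_{i-1}}x$ and of these auxiliary variables, and it is independent of $\Theta^{N_i}x$. Hence it is independent of the Brownian motions of all later blocks. We reverse the increments of each block in time and concatenate the blocks. This gives a Brownian motion in the range of $\Sigma$, which we complete by independent coordinates in the kernel. The error is summed as in the proof of Theorem \ref{mart}(2).
\end{proof}

\begin{thebibliography}{CDKM20}

\bibitem[AJK14]{AJK14} A. Alfonsi, B. Jourdain and A. Kohatsu-Higa, Pathwise optimal transport bounds between a one-dimensional diffusion and its Euler scheme, Ann. Appl. Probab. 24 (2014).

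\bibitem[AD99]{AD99} L. Andersson and B. K. Driver, Finite dimensional approximations to Wiener measure and path integral formulas on manifolds, J. Funct. Anal. 165 (1999).

\bibitem[Bal00]{Bal00} V. Baladi, Positive Transfer Operators and Decay of Correlations, World Scientific, 2000.

\bibitem[Ben88]{Ben88} G. Ben Arous, D\'eveloppement asymptotique du noyau de la chaleur hypoelliptique hors du cut-locus, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).

\bibitem[BLW14]{BLW14} I. Berkes, W. Liu and W. B. Wu, Koml\'os--Major--Tusn\'ady approximation under dependence, Ann. Probab. 42 (2014).

\bibitem[BGV92]{BGV92} N. Berline, E. Getzler and M. Vergne, Heat Kernels and Dirac Operators, Springer, 1992.

\bibitem[Bol82]{Bol82} E. Bolthausen, Exact convergence rates in some martingale central limit theorems, Ann. Probab. 10 (1982).

\bibitem[BIK14]{BIK14} D. Burago, S. Ivanov and Y. Kurylev, A graph discretization of the Laplace--Beltrami operator, J. Spectr. Theory 4 (2014).

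\bibitem[Cha12]{Cha12} S. Chatterjee, A new approach to strong embeddings, Probab. Theory Related Fields 152 (2012).

\bibitem[CW26]{CW26} X. Cheng and N. Wu, Learning manifold diffusion semigroups from graph transition matrices, arXiv:2605.25383.

\bibitem[CDKM20]{CDKM20} C. Cuny, J. Dedecker, A. Korepanov and F. Merlev\`ede, Rates in almost sure invariance principle for quickly mixing dynamical systems, Stoch. Dyn. 20 (2020).

\bibitem[Dav14]{Dav14} A. M. Davie, KMT theory applied to approximations of SDE, in Stochastic Analysis and Applications 2014, Springer, 2014.

\bibitem[Ein89]{Ein89} U. Einmahl, Extensions of results of Koml\'os, Major, and Tusn\'ady to the multivariate case, J. Multivariate Anal. 28 (1989).

\bibitem[EMZ20]{EMZ20} R. Eldan, D. Mikulincer and A. Zhai, The CLT in high dimensions: quantitative bounds via martingale embedding, Ann. Probab. 48 (2020).

\bibitem[ER70]{ER70} P. Erd\H os and A. R\'enyi, On a new law of large numbers, J. Analyse Math. 23 (1970).

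\bibitem[FK24]{FK24} P. K. Friz and Y. Kifer, Almost sure diffusion approximation in averaging via rough paths theory, Electron. J. Probab. 29 (2024).

\bibitem[Gou10]{Gou10} S. Gou\"ezel, Almost sure invariance principle for dynamical systems by spectral methods, Ann. Probab. 38 (2010).

\bibitem[HP86]{HP86} U. G. Haussmann and E. Pardoux, Time reversal of diffusions, Ann. Probab. 14 (1986).

\bibitem[HKZ12]{HKZ12} D. Hsu, S. M. Kakade and T. Zhang, A tail inequality for quadratic forms of subgaussian random vectors, Electron. Commun. Probab. 17 (2012).

\bibitem[Hsu02]{Hsu02} E. P. Hsu, Stochastic Analysis on Manifolds, American Mathematical Society, 2002.

\bibitem[IK22]{IK22} S. Ishiwata and H. Kawabi, A graph discretized approximation of semigroups for diffusion with drift and killing on a complete Riemannian manifold, arXiv preprint, November 2022.

\bibitem[IKK17]{IKK17} S. Ishiwata, H. Kawabi and M. Kotani, Long time asymptotics of non-symmetric random walks on crystal lattices, J. Funct. Anal. 272 (2017).

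\bibitem[IKT26]{IKT26} S. Ishiwata, H. Kawabi and K. Tsunoda, Hydrodynamic limit of exclusion processes with killing on weighted Riemannian manifolds via a graph discretization, arXiv:2609.06892.

\bibitem[J{\o}r75]{Jor75} E. J{\o}rgensen, The central limit problem for geodesic random walks, Z. Wahrsch. Verw. Gebiete 32 (1975).

\bibitem[Kie69]{Kie69} J. Kiefer, On the deviations in the Skorokhod--Strassen approximation scheme, Z. Wahrsch. Verw. Gebiete 13 (1969).

\bibitem[KMT75]{KMT75} J. Koml\'os, P. Major and G. Tusn\'ady, An approximation of partial sums of independent RV's, and the sample DF. I, II, Z. Wahrsch. Verw. Gebiete 32 (1975) and 34 (1976).

\bibitem[Kor18]{Kor18} A. Korepanov, Rates in almost sure invariance principle for dynamical systems with some hyperbolicity, Comm. Math. Phys. 363 (2018).

\bibitem[Kur78]{Kur78} T. G. Kurtz, Strong approximation theorems for density dependent Markov chains, Stochastic Process. Appl. 6 (1978).

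\bibitem[KD01]{KD01} H. J. Kushner and P. Dupuis, Numerical Methods for Stochastic Control Problems in Continuous Time, 2nd ed., Springer, 2001.

\bibitem[MR15]{MR15} F. Merlev\`ede and E. Rio, Strong approximation for additive functionals of geometrically ergodic Markov chains, Electron. J. Probab. 20 (2015).

\bibitem[Str67]{Str67} V. Strassen, Almost sure behavior of sums of independent random variables and martingales, Proc. Fifth Berkeley Symposium, Vol. II, 1967.

\bibitem[SV79]{SV79} D. W. Stroock and S. R. S. Varadhan, Multidimensional Diffusion Processes, Springer, 1979.

\bibitem[Zai98]{Zai98} A. Yu. Zaitsev, Multidimensional version of the results of Koml\'os, Major and Tusn\'ady for vectors with finite exponential moments, ESAIM Probab. Statist. 2 (1998).

\end{thebibliography}
\end{document}
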